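\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\begin{document}
\title{Regularity of the Hamiltonian along Characteristics and Elastic Impacts of a String on a Curved Obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
A vibrating string is confined by a rigid obstacle. An energy conserving motion is known to exist when the obstacle is flat or hollow and no force is applied. For other profiles, or for a string pressed onto the obstacle by gravity, the general existence theory, which goes back to Bamberger and Schatzman (1983), supplies weak solutions that may lose energy. We prove that a conservative motion exists for all time and all admissible data of finite energy, for every profile whose slope is continuous or has bounded variation, and in the presence of external forces. The string may move in $\R^n$, and the admissible region need not be convex. The proof takes from optimal control the principle that the variation of the Hamiltonian is governed by the data, and not by the multiplier of a state constraint. We establish this principle along characteristics, in a form that survives uniform limits. Two applications are given: a bound on the slopes of a plane string, and the persistence through impacts of the gauge conditions for a relativistic string.
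\end{abstract}

\section{Introduction}

Consider the following description of a string moving against a rigid obstacle:
\[
(P)\left\{\begin{array}{l}
\mbox{Find } u:[0,\infty)\times[0,\ell]\to\R^n \mbox{ and a measure } \mu\geq 0 \mbox{ s.t.}\\
u_{tt}-u_{xx}=f(t,x,u,Du)-\nabla_u h(x,u)\,\mu,\\
h(x,u(t,x))\leq 0\quad\mbox{for all }(t,x),\\
\mathrm{supp}\,\mu\subset\{(t,x)\,|\,h(x,u(t,x))=0\},\\
u(t,0)=u(t,\ell)=0,\quad u(0,.)=u_0,\quad u_t(0,.)=u_1 .
\end{array}\right.
\]
Here $Du=(u_t,u_x)$ and $f$ is the applied force. The inequality is a state constraint, and its multiplier $\mu$ is the reaction of the obstacle. The classical case is that of a plane string above a profile $\phi$, for which $n=1$ and $h(x,u)=\phi(x)-u$.

These relations do not fix the speed of rebound. If $\phi=0$ and $f=0$ then, away from the ends, they are satisfied both by $u=|1-t|$ and by $u=\max\{1-t,0\}$. Following Schatzman \cite{S80}, we select elastic impacts by requiring that the reaction do no work. A solution is called \emph{conservative} if, in the sense of distributions,
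\begin{equation}\label{energy}
\partial_t e-\partial_x(u_t\cdot u_x)=f\cdot u_t,\qquad e:=\tfrac12\big(|u_t|^2+|u_x|^2\big).
\end{equation}

For a point mass, conservative motions can be obtained by penalizing the constraint \cite{S78,BP}. For a string this is not automatic, since energy may escape to high frequencies as the penalty parameter vanishes. Two kinds of result are available in the classical case. The first is due to Amerio and Prouse \cite{AP} for a flat obstacle, and to Schatzman \cite{S80} for a hollow one:

(I): \emph{`$\phi''\geq0$ and $f=0$' $\implies$ `there is a unique conservative solution'.}

Fern\'andez-Real and Figalli \cite{FF} have since obtained Lipschitz bounds in the flat case and treated two flat obstacles. A point obstacle is studied in \cite{S80b}. The sign condition in (I) makes the string move away after an impact, so that the solution can be built from the curve of first contact. The construction breaks down if the obstacle bulges towards the string, as the bridge of a sitar does, or if gravity presses the string onto a flat floor. Impacts may then accumulate, and may alternate with lasting contact. For such problems we have only:

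(II): \emph{`$\phi$ is a general profile' $\implies$ `there is a weak solution, which may lose energy'.}

This was proved by Bamberger and Schatzman \cite{BS}, who showed that their penalty method gives a conservative limit when the obstacle is flat. Bonafini, Novaga and Orlandi \cite{BNO} construct weak solutions satisfying an energy inequality in any space dimension. To our knowledge, the gap between (I) and (II) has remained open:

(Q): \emph{`Does a conservative solution exist without sign conditions on $\phi''$ and $f$?'}

We answer (Q) affirmatively. More precisely:
\begin{itemize}
\item[(i):] Problem $(P)$ has a global conservative solution for all admissible data of finite energy. The profile may have any continuous slope, or any slope of bounded variation. The result holds for $\R^n$-valued strings and nonconvex constraints.
\item[(ii):] The solution obeys a pointwise law of reflection, and it is a strong limit of solutions to exponentially penalized problems.
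\item[(iii):] Along characteristics, the Hamiltonian has variation bounded by that of the data. We deduce Lipschitz estimates for plane strings, and the preservation of the gauge conditions for relativistic strings.
\end{itemize}

The guiding idea comes from Palladino and Vinter \cite{PV}. In a state constrained control problem the costate is driven by a measure and may jump. They show that this measure nevertheless contributes nothing to the variation of the Hamiltonian, which is bounded by the variation of the data alone. They prove such a bound for penalized problems and then pass to the limit.

Problem $(P)$ has the same structure along each characteristic. Put $R=u_t+u_x$ and $S=u_t-u_x$, so that the Hamiltonian density is $e=\frac14(|R|^2+|S|^2)$. Like a costate, $R$ solves an ordinary differential equation driven by the multiplier. For a flat obstacle and $f=0$, an elastic impact reverses the sign of $R$, and $|R|$ is constant \cite{S80,FF}. In general we expect $|R-\phi'|$ to vary only as much as $f$ and $\phi'$ force it to.

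The difficulty lies in the passage to the limit, because $R$ and $S$ are known to converge only weakly. We therefore replace the Hamiltonian by an integrated version. Write $v=h(x,u)$, and associate with a characteristic segment with ends $A$, $A'$ the number
\[
d=2\max_{[A,A']}v-v(A)-v(A').
\]
As the segment shrinks, $d$ divided by its length recovers the modulus of the derivative of $v$. Unlike that modulus, $d$ is continuous under uniform convergence. We show that, for an exponential penalty, a smoothed form of $d$ obeys an estimate in which the multiplier does not appear.

Some of these ingredients have a history. A running extremum occurs in the explicit formula proposed in \cite{BS} for a flat obstacle, the validity of which is examined in \cite{FF}; we do not use that formula. The expression $d$ is the usual distance on the tree coded by the function $-v$. When $h=-u$ and $f=0$, our penalized equation is Liouville's equation \cite{L}, and the cancellation in Section 6 reflects its classical integrability.

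\emph{Notation:} $|.|$ is the Euclidean norm, and $\Sigma=\R\times(0,\ell)$. Countable sets may be finite or empty. The letters $c$, $C$ denote positive constants which do not depend on the penalty parameter. For standard facts about functions of bounded variation and disintegration of measures we refer to \cite{AFP}.

\section{Variation along Characteristics}

Introduce coordinates $(\xi,\eta)$ by $t=\xi+\eta$, $x=\xi-\eta$. Then
\[
R=u_\xi,\qquad S=u_\eta,\qquad u_{tt}-u_{xx}=u_{\xi\eta},\qquad dt\,dx=2\,d\xi\,d\eta .
\]
We regard functions as depending on either pair of variables, and identify functions with measures by means of $dt\,dx$. A \emph{rectangle} is a product $K=I\times J$ of bounded open intervals in the variables $(\xi,\eta)$.

\textbf{Definition.} A finite measure $\mu\geq0$ on $K$ is \emph{transversal} if its projections on $I$ and on $J$ have square integrable densities.

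Such a measure disintegrates as $\mu=2\mu_\xi(d\eta)\,d\xi$, and $\xi\mapsto\mu_\xi(J)$ belongs to $L^2(I)$. A property that holds at all points of almost every characteristic of one family therefore holds $\mu$-a.e. The next proposition, proved in the Appendix, expresses the work done by a transversal reaction in terms of one-sided limits.

\begin{prop}\label{calc}
Let $u\in H^1(K;\R^n)$ be continuous, and suppose that $u_{\xi\eta}=F-g\mu$ in $K$, where $F\in L^2$, $g$ is bounded and continuous, and $\mu$ is transversal.
\begin{itemize}
\item[(a):] For a.e.\ $\xi$, the function $R(\xi,.)$ has bounded variation, with derivative $F\,d\eta-g\mu_\xi$. Its essential supremum $R^*(\xi)$ satisfies
\[
R^*(\xi)\leq |J|^{-1}\!\int_J|R|\,d\eta+\int_J|F|\,d\eta+\|g\|_\infty\,\mu_\xi(J).
\]
The same holds for $S(.,\eta)$ and $S^*(\eta)$, with the variables exchanged.
\item[(b):] Let $R^\pm$, $S^\pm$ be the one-sided limits of these functions, and put $\tilde R=\frac12(R^++R^-)$, $\tilde S=\frac12(S^++S^-)$. Then
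\[
\partial_\eta|R|^2=2R\cdot F-2(g\cdot\tilde R)\mu,\qquad
\partial_\xi|S|^2=2S\cdot F-2(g\cdot\tilde S)\mu .
\]
Consequently
\begin{equation}\label{production}
\partial_te-\partial_x(u_t\cdot u_x)=F\cdot u_t+\pi,\qquad \pi:=-\tfrac12\,g\cdot(\tilde R+\tilde S)\,\mu .
\end{equation}
\item[(c):] On every line $x=x_0$, the function $t\mapsto u(t,x_0)$ is locally absolutely continuous in $K$, with derivative $\frac12(\tilde R+\tilde S)$.
\end{itemize}
\end{prop}

\section{Main Results}

The hypotheses on the data of $(P)$ are as follows.

\textbf{(H1):} $h$ and $\nabla_uh$ are locally Lipschitz on $[0,\ell]\times\R^n$, and $\nabla_uh\neq0$ wherever $h=0$. Also $h(0,0)<0$ and $h(\ell,0)<0$.

\textbf{(H2):} There is a countable set $\cN\subset[0,\ell]$ such that $h_x(x,u)$ exists for $x\notin\cN$, and the restriction of $h_x$ to $([0,\ell]\setminus\cN)\times\R^n$ is continuous.

\textbf{(H3):} $f(t,x,u,Du)=f_0(t,x,u)+B(t,x)Du$, where $B$ is a bounded measurable matrix function. The function $f_0$ is measurable, it is Lipschitz in $u$ uniformly in $(t,x)$, and $f_0(.,.,0)\in L^2((0,T)\times(0,\ell))$ for every $T$.

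\textbf{(H4):} $u_0\in H^1_0(0,\ell;\R^n)$, $u_1\in L^2(0,\ell;\R^n)$, and $h(x,u_0(x))\leq0$ for all $x$.

An impact may occur at $t=0$, so it is convenient to impose the initial conditions through the past. Let $w$ be the \emph{free motion}, that is, the solution of $w_{tt}=w_{xx}$ on $\Sigma$ with the boundary and initial values in $(P)$. Given $u$, write $F=f(t,x,u,Du)$ for $t>0$ and $F=0$ for $t<0$, and put
\[
v=h(x,u),\qquad g=\nabla_uh(x,u),\qquad Z=\{(t,x)\,|\,t\geq0,\ v(t,x)=0\}.
\]
A \emph{weak solution} is a pair $(u,\mu)$ with the following properties. First, $u\in L^\infty_{loc}(\R;H^1_0)$ and $u_t\in L^\infty_{loc}(\R;L^2)$, so that $u$ is continuous. Second, $u=w$ for $t\leq0$ and $v\leq0$ for $t\geq0$. Third, $\mu\geq 0$ is a Radon measure on $\Sigma$, supported in $Z$, and $u_{tt}-u_{xx}=F-g\mu$ in $\Sigma$. Set
\[
E(t)=\int_0^\ell e(t,x)\,dx,\qquad E_0=\tfrac12\int_0^\ell\big(|u_1|^2+|u_0'|^2\big)dx .
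\]

\begin{thm}\label{main}
Assume (H1)--(H4). Then $(P)$ has a weak solution $(u,\mu)$ such that $\mu$ is transversal near every point of $\Sigma$, and
\begin{itemize}
\item[(i):] $g\cdot\tilde R+h_x(x,u)=0$ and $g\cdot\tilde S-h_x(x,u)=0$ at $\mu$-a.e.\ point with $x\notin\cN$;
\item[(ii):] $\partial_te-\partial_x(u_t\cdot u_x)=F\cdot u_t$ in $\Sigma$;
\item[(iii):] $E(t)=E_0+\int_0^t\int_0^\ell F\cdot u_t\,dx\,ds$ for a.e.\ $t>0$;
\item[(iv):] if $\nabla_uh(x,u_0)\cdot u_1\leq0$ a.e.\ on $\{x\,|\,h(x,u_0(x))=0\}$, then $\mu$ does not charge $\{t=0\}$, and $(u,u_t)(t)$ has essential limit $(u_0,u_1)$ in $H^1_0\times L^2$ as $t\downarrow0$.
\end{itemize}
Furthermore, let $u_\eps$ solve
\[
(P_\eps)\qquad u_{tt}-u_{xx}=f(t,x,u,Du)-\nabla_uh(x,u)\,\exp\big(h(x,u)/\eps\big),\quad t>0,
\]
with the boundary and initial values in $(P)$. Then
\begin{itemize}
\item[(v):] every sequence $\eps\downarrow0$ has a subsequence along which $u_\eps$ converges to such a solution, uniformly and strongly in $H^1((0,T)\times(0,\ell))$ for every $T$.
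\end{itemize}
\end{thm}

\textbf{Comments}
\begin{itemize}
\item[(a):] Condition (i) is the law of reflection. At an impact, the derivatives of $v$ along both characteristics change sign. On the diffuse part of the reaction they vanish. Nothing is assumed about the number of impacts or the shape of $Z$.
\item[(b):] Two curved obstacles $\phi_1<\phi_2$ correspond to $h=(u-\phi_1)(u-\phi_2)$. Inhomogeneous strings are also covered. If the density and the tension are positive Lipschitz functions, taking travel time as the space variable gives $u_{tt}-u_{xx}=(\zeta'/\zeta)u_x$, where $\zeta$ is the impedance. Multiplying (ii) by $\zeta$ then gives conservation of the physical energy.
\item[(c):] We do not assert uniqueness, which fails even for a point mass under a smooth force \cite{S78}. Nor do we treat profiles whose slope has uncountably many discontinuities, or membranes. The argument relies on there being a single space variable.
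\end{itemize}

\section{Application 1: The Plane String and its Slopes}

We return to the classical problem, in which $n=1$ and $h=\phi(x)-u$. The estimate (\ref{var}) below is the counterpart for strings of the variation estimate in \cite{PV}. As in that paper, it leads to a bound on slopes.

\begin{cor}
Let $\phi$ be Lipschitz, with $\phi(0)<0$ and $\phi(\ell)<0$, and let $\phi'$ be continuous or of bounded variation. Assume (H3) and (H4). Then $(P)$ has a conservative solution, and it satisfies (iii).

Suppose that $\phi'$ is both continuous and of bounded variation. Then $|R-\phi'|$ is continuous on a.e.\ characteristic $\xi=\mathrm{const}$. For any two points $A_j=(t_j,x_j)\in\Sigma$ on such a characteristic, with $t_1<t_2$,
\begin{equation}\label{var}
\Big|\,|R-\phi'|(A_2)-|R-\phi'|(A_1)\Big|\leq\int_{t_1}^{t_2}|F|\,dt+\mathrm{Var}\,(\phi';[x_2,x_1]).
\end{equation}
The analogous estimate holds for $|S+\phi'|$ on the other family. If, in addition, $B=0$ and $f_0$, $u_0'$, $u_1$ are bounded, then $u$ is Lipschitz on $[0,T]\times[0,\ell]$ for every $T$.
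\end{cor}

\textbf{Proof.} Hypotheses (H1) and (H2) hold, with $\cN$ the set of jumps of $\phi'$. The first assertion thus follows from Thm.~\ref{main}.

Now let $\phi'$ be continuous and of bounded variation. On a typical characteristic put $r(\eta)=R(\xi,\eta)-\phi'(\xi-\eta)$. By Prop.~\ref{calc}(a), the derivative of $r$ is $\sigma+\mu_\xi$, where $\sigma$ is the nonatomic measure $F\,d\eta-d[\phi'(\xi-\eta)]$. By (i), the mean $\tilde r$ of the one-sided limits of $r$ vanishes $\mu_\xi$-a.e. Hence $d(r^2)=2\tilde r\sigma$, and $r^2$ is continuous. For $\delta>0$ the chain rule gives $|d\sqrt{r^2+\delta}\,|\leq|\sigma|$. Letting $\delta\downarrow0$ proves (\ref{var}). The argument for $S$ is the same.

Near the ends $\mu$ vanishes, and the boundary condition gives $R=-S$ at $x=0$ and $x=\ell$. Follow a characteristic backwards from a time $t\leq T$, reflecting it at the ends. It has at most $T/\ell+2$ straight pieces in $t\geq 0$. Applying (\ref{var}) to each of them bounds $|R|$ and $|S|$ a.e.\ by
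\[
\|u_1\|_\infty+\|u_0'\|_\infty+T\|f_0\|_\infty+(T/\ell+2)\big(\mathrm{Var}\,\phi'+2\|\phi'\|_\infty\big).\qquad\Box
\]

\section{Application 2: Strings in Space}

Let the string move freely in a fixed region $\{u\in\R^n\,|\,h(u)\leq0\}$, for example the exterior of finitely many disjoint smooth bodies. The data are now autonomous in both variables, and we obtain the analogue of the constancy of the Hamiltonian.

\begin{cor}
Assume (H1) and (H4), with $h$ independent of $x$, and let $f=0$. Then the solution given by Thm.~\ref{main} satisfies
\[
|u_t\pm u_x|=|w_t\pm w_x|\quad\mbox{a.e.},
\]
where $w$ is the free motion. In particular, if $|u_1\pm u_0'|=1$ a.e., then
\begin{equation}\label{gauge}
u_t\cdot u_x=0\quad\mbox{and}\quad|u_t|^2+|u_x|^2=1\quad\mbox{a.e.}
\end{equation}
\end{cor}

\textbf{Proof.} By (i) and Prop.~\ref{calc}(b), $\partial_\eta|R|^2=\partial_\xi|S|^2=0$ in $\Sigma$. At the ends, $|R|=|S|$. The free motion satisfies the same relations, and it agrees with $u$ for $t<0$. Following characteristics proves the first assertion. The second follows because $|w_t\pm w_x|=1$ a.e.\ for such data. \hfill$\Box$

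The wave equation together with (\ref{gauge}) describes a relativistic string in the orthonormal gauge. The corollary therefore provides global motions of such a string among obstacles. The conditions (\ref{gauge}) are nonconvex, and are not in general stable under weak limits.

\section{Preliminary Analysis: Exponential Penalization}

We extend $u_\eps$ by $w$ for $t<0$, and attach the subscript $\eps$ to the associated quantities $F$, $v$, $g$, $R$, $S$, $E$. Put $m_\eps=\exp(v_\eps/\eps)$ for $t\geq0$ and $m_\eps=0$ for $t<0$. Then
\begin{equation}\label{pen}
\partial_\eta R_\eps=\partial_\xi S_\eps=F_\eps-g_\eps m_\eps\quad\mbox{in }\Sigma .
\end{equation}

\begin{lem}\label{compact}
For $0<\eps\leq 1$, problem $(P_\eps)$ has a global solution. Every sequence $\eps\downarrow0$ has a subsequence for which there is a weak solution $(u,\mu)$ of $(P)$ such that, on bounded time intervals,
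\[
u_\eps\to u\mbox{ uniformly},\qquad Du_\eps\rightharpoonup Du\mbox{ and }F_\eps\rightharpoonup F\mbox{ in }L^2,\qquad m_\eps\,dt\,dx\rightharpoonup\mu .
\]
Each point of $Z$ lies in a rectangle $K=I\times J$, with closure in $\Sigma$, on which $\mu$ is transversal and, for small $\eps$,
\begin{equation}\label{local}
c\leq|g_\eps|\leq C,\qquad\|R^*_\eps\|_{L^2(I)}+\|S_\eps^*\|_{L^2(J)}\leq C .
\end{equation}
\end{lem}

\textbf{Proof.} The right side of $(P_\eps)$ is Lipschitz on bounded sets, as a map from $H^1_0\times L^2$ to $L^2$. The contraction principle gives a local solution $(u_\eps,\partial_tu_\eps)$, continuous with values in $H^1_0\times L^2$. Its energy identity and (H4) yield
\begin{equation}\label{penenergy}
E_\eps(t)+\eps\int_0^\ell m_\eps(t,x)\,dx\leq E_0+\eps\ell+\int_0^t\!\!\int_0^\ell F_\eps\cdot\partial_tu_\eps\,dx\,ds .
\end{equation}
By (H3) and the inequalities of Poincar\'e and Gronwall, the left side is bounded on bounded time intervals, uniformly in $\eps$. So the solutions are global. By interpolation they are locally bounded in $C^{1/2}$, and we obtain the first three convergences along a subsequence.

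If $v>0$ at a point with $t\geq0$, then $\eps\int m_\eps\,dx\to\infty$ at that time, contrary to (\ref{penenergy}). Thus $v\leq0$ for $t\geq0$. It also follows that $m_\eps\to0$ locally uniformly outside $Z$. By (H1), $Z$ does not meet the lines $x=0$ and $x=\ell$.

Take a point of $Z$, and let $b$ be the unit vector in the direction of $g$ there. By uniform convergence, the point lies in a rectangle $I'\times J'$, with closure in $\Sigma$, on which $b\cdot g_\eps\geq c$ for small $\eps$. Let $K=I\times J$ be a smaller rectangle about the point, with closure in $I'\times J'$. Choose $\beta\in C^1_c(J')$ with $\beta\geq0$ and $\beta=1$ on $J$. Testing (\ref{pen}) with $\beta(\eta)b$ gives, for a.e.\ $\xi\in I$,
\[
c\int_Jm_\eps\,d\eta\leq\int_{J'}\big(\beta\,b\cdot F_\eps+\beta'\,b\cdot R_\eps\big)d\eta .
\]
The right side is bounded in $L^2(I)$. In the same way, $\int_Im_\eps\,d\xi$ is bounded in $L^2(J)$. Now (\ref{local}) follows from Prop.~\ref{calc}(a), applied to $u_\eps$.

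These bounds show that the measures $m_\eps\,dt\,dx$ are locally bounded. A further subsequence converges to a measure $\mu$, which is supported in $Z$ and is transversal on each $K$. Since $g_\eps\to g$ locally uniformly, we can pass to the limit in (\ref{pen}). \hfill$\Box$

Fix this subsequence and one of the rectangles $K$. By Fubini's theorem, almost every $q\in J$ has the following property, for $u$ and for every $u_\eps$ in the sequence: the restriction to the line $\eta=q$ is absolutely continuous, and its derivative agrees, for a.e.\ $\xi$, with both one-sided limits of the corresponding $R$ at $(\xi,q)$. Choose a countable dense set $\mathcal D\subset J$ of such points.

For $q<q'$ in $\mathcal D$ and $\xi\in I$ with $\xi>-q'$, put $a(\xi)=\max\{q,-\xi\}$. Thus $[a(\xi),q']$ is the part of $[q,q']$ on which $t\geq0$. Define
\[
d(\xi)=2\max_{a(\xi)\leq\eta\leq q'}v(\xi,\eta)-v(\xi,q)-v(\xi,q').
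\]
For a set $Q\subset K$, let $\omega_\eps(Q)$ be the oscillation of $h_x(x,u_\eps)$ over the points of $Q$ with $x\notin\cN$, and put $\omega(Q)=\limsup_\eps\omega_\eps(Q)$. By (H2) and uniform convergence,
\begin{equation}\label{osc}
\omega(Q)\to0\quad\mbox{as $Q$ shrinks to a point with }x\notin\cN .
\end{equation}
The following variation estimate is the main step.

\begin{prop}\label{key}
There is a function $\Gamma\in L^2(K)$ such that, whenever $q<q'$ lie in $\mathcal D$, and $\xi_0<\xi_1$ lie in $I$ with $\xi_0>-q'$,
\begin{equation}\label{keyest}
d(\xi_1)-d(\xi_0)\geq-\int_{\xi_0}^{\xi_1}\!\!\int_q^{q'}\Gamma\,d\eta\,d\xi-2(\xi_1-\xi_0)\,\omega(Q),
\end{equation}
where $Q=[\xi_0,\xi_1]\times[q,q']$.
\end{prop}

\textbf{Proof.} We first work with fixed $\eps$, and omit the subscript from $u$, $v$, $g$, $m$, $R$, $S$, $F$. Put $\kappa=|g|^2$ and $y=g\cdot R$. By (H1) and (H2), $h$ is differentiable at every point with $x\notin\cN$. The chain rule and (\ref{pen}) give, almost everywhere,
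\begin{equation}\label{chain}
v_\xi=y+h_x,\qquad y_\eta=G-\kappa m,\qquad G:=g\cdot F+g_\eta\cdot R .
\end{equation}
Since $\nabla_uh$ is locally Lipschitz, we have
\[
|\kappa_\xi|\leq C(1+R^*(\xi)),\qquad |G|\leq C\big(|F|+(1+S^*(\eta))R^*(\xi)\big).
\]
By (\ref{local}), $G$ is bounded in $L^2(K)$ uniformly in $\eps$.

Define
\[
M(\xi,\eta)=\int_q^\eta\kappa m\,d\eta',\qquad \nu(\xi)=M(\xi,q')=\int_{a(\xi)}^{q'}\kappa e^{v/\eps}\,d\eta .
\]
The function $\Psi=\kappa e^{v/\eps}$ is positive and continuous, and belongs to $H^1(K)$. Hence $\nu$ is positive and absolutely continuous on $[\xi_0,\xi_1]$. Its derivative is $\int_{a(\xi)}^{q'}\Psi_\xi\,d\eta$, plus the positive term $\Psi(\xi,-\xi)$ when $-\xi>q$. Writing $dM=\kappa m\,d\eta$, we obtain
\begin{equation}\label{dnu}
\eps\nu'(\xi)\geq\int_q^{q'}\Big(y+h_x+\eps\frac{\kappa_\xi}{\kappa}\Big)dM\quad\mbox{for a.e.\ }\xi .
\end{equation}

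Fix such a $\xi$ and suppress it. By (\ref{chain}),
\[
y(\eta)=y(q)+\int_q^\eta G-M(\eta),\qquad y(q')=y(q)+\int_q^{q'}G-\nu .
\]
Since $\int_q^{q'}M\,dM=\nu^2/2$, it follows that
\begin{equation}\label{cancel}
\frac2\nu\int_q^{q'}y\,dM=y(q)+y(q')+\frac1\nu\int_q^{q'}\Big(\int_q^\eta G-\int_\eta^{q'}G\Big)dM(\eta).
\end{equation}
The last term has modulus at most $\int_q^{q'}|G|\,d\eta$, however large the reaction may be. We also have, for a.e.\ $\xi$,
\[
\frac2\nu\int_q^{q'}h_x\,dM\geq h_x|_{\eta=q}+h_x|_{\eta=q'}-2\omega_\eps(Q).
\]
Multiply (\ref{dnu}) by $2/\nu$, insert these relations, and use $v_\xi=y+h_x$ on the lines $\eta=q$ and $\eta=q'$. This gives
\[
\frac{d}{d\xi}\Big\{2\eps\log\nu(\xi)-v(\xi,q)-v(\xi,q')\Big\}\geq-\int_q^{q'}|G|\,d\eta-2\omega_\eps(Q)-C\eps(1+R^*(\xi)).
\]

Now restore the subscript, integrate over $[\xi_0,\xi_1]$, and let $\eps\downarrow0$. The functions $v_\eps$ converge uniformly to the continuous function $v$, and $c\leq\kappa_\eps\leq C$. Therefore, for each $\xi\in[\xi_0,\xi_1]$,
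\[
\eps\log\nu_\eps(\xi)\to\max_{a(\xi)\leq\eta\leq q'}v(\xi,\eta).
\]
The integral of the term $C\eps(1+R^*_\eps)$ tends to zero, by (\ref{local}). Taking for $\Gamma$ any weak cluster point of $|G_\eps|$ in $L^2(K)$, we arrive at (\ref{keyest}). \hfill$\Box$

\section{Proof of Theorem \ref{main}}

Let $(u,\mu)$ be the limit in Lemma \ref{compact}. The measure $\mu$ is transversal near each point of $Z$ and vanishes elsewhere, so Prop.~\ref{calc} applies near every point of $\Sigma$. We shall show that the measure $\pi$ in (\ref{production}) is nonnegative, which means that no energy is lost. Comparison with (\ref{penenergy}) will then force $\pi=0$.

\emph{Step 1: contact points with $x\notin\cN$.} Fix a rectangle $K$ as in Section 6. Since $\mathcal D$ and $\cN$ are countable, almost every $\xi_0\in I$ has all of the following properties:
\begin{itemize}
\item $R(\xi_0,.)$ has bounded variation, and $\Gamma(\xi_0,.)$ is integrable;
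\item for each $q\in\mathcal D$, we have $\xi_0-q\notin\cN$, and $u(.,q)$ is differentiable at $\xi_0$ with derivative $R^+(\xi_0,q)=R^-(\xi_0,q)$;
\item for all $q<q'$ in $\mathcal D$, $\xi_0$ is a Lebesgue point of $\xi\mapsto\int_q^{q'}\Gamma\,d\eta$.
\end{itemize}
Take such a $\xi_0$, and any $\eta_0$ such that $(\xi_0,\eta_0)\in Z\cap K$ and $\xi_0-\eta_0\notin\cN$. Choose $q<\eta_0<q'$ in $\mathcal D$, close to $\eta_0$. Since $\xi_0+\eta_0\geq0$, we have $\xi_0>-q'$ and $\eta_0\in[a(\xi_0),q']$.

The maximum in the definition of $d(\xi)$ is zero at $\xi=\xi_0$, and is nonpositive for $\xi>\xi_0$. So (\ref{keyest}) implies
\[
\Big[v(\xi,q)+v(\xi,q')\Big]_{\xi=\xi_0}^{\xi=\xi_1}\leq\int_{\xi_0}^{\xi_1}\!\!\int_q^{q'}\Gamma\,d\eta\,d\xi+2(\xi_1-\xi_0)\,\omega(Q).
\]
Divide by $\xi_1-\xi_0$ and let $\xi_1\downarrow\xi_0$. With $Q'=[\xi_0,\xi_0+q'-q]\times[q,q']$, we find
\[
(g\cdot R+h_x)(\xi_0,q)+(g\cdot R+h_x)(\xi_0,q')\leq\int_q^{q'}\Gamma(\xi_0,\eta)\,d\eta+2\omega(Q').
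\]
Let $q\uparrow\eta_0$ and $q'\downarrow\eta_0$ in $\mathcal D$. By (\ref{osc}), the right side tends to zero. By (H2), the left side tends to $2(g\cdot\tilde R+h_x)(\xi_0,\eta_0)$.

The reflection $x\mapsto\ell-x$ exchanges the two families of characteristics and changes the sign of $h_x$, so the same argument applies to $S$. Since $\mu$ is transversal and supported in $Z$, we conclude that
\begin{equation}\label{onesided}
g\cdot\tilde R+h_x\leq0,\qquad g\cdot\tilde S-h_x\leq0\qquad\mu\mbox{-a.e.\ on }\{x\notin\cN\}.
\end{equation}
Adding these inequalities shows that $\pi\geq0$ on $\{x\notin\cN\}$.

\emph{Step 2: the lines $x=x_0\in\cN$.} By transversality, the restriction of $\mu$ to such a line is absolutely continuous with respect to $dt$. The function $t\mapsto h(x_0,u(t,x_0))$ is nonpositive for $t\geq 0$, and it vanishes at contact times. By Prop.~\ref{calc}(c), its derivative is $\frac12g\cdot(\tilde R+\tilde S)$ almost everywhere. This derivative vanishes at a.e.\ contact time, so $\pi=0$ on the line. As $\cN$ is countable, $\pi\geq0$ on $\Sigma$.

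\emph{Step 3: conservation of energy.} Extend $u$ and $F$ to be odd and $2\ell$-periodic in $x$. Near the lines $x=0$ and $x=\ell$ the extended functions satisfy $u_{\xi\eta}=F$, so (\ref{production}) holds there with $\pi=0$. Integrate (\ref{production}) over a period, and recall that $E=E_0$ for $t<0$. Writing $\Sigma_t=[0,t]\times(0,\ell)$, we obtain
\begin{equation}\label{limitenergy}
E(t)=E_0+\int_{\Sigma_t}F\cdot u_t+\pi(\Sigma_t)\quad\mbox{for a.e.\ }t>0 .
\end{equation}
Define the locally bounded, nondecreasing function
\[
\Delta(t)=\limsup_\eps\,\tfrac12\|Du_\eps-Du\|^2_{L^2(\Sigma_t)} .
\]
By weak convergence, $\limsup_\eps\int_0^T(E_\eps-E)\,dt=\Delta(T)$. By weak convergence, (H3) and the uniform convergence of $u_\eps$,
\[
\limsup_\eps\int_{\Sigma_t}\big(F_\eps\cdot\partial_tu_\eps-F\cdot u_t\big)=\limsup_\eps\int_{\Sigma_t}(F_\eps-F)\cdot(\partial_tu_\eps-u_t)\leq C\Delta(t).
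\]
Subtract (\ref{limitenergy}) from (\ref{penenergy}) and integrate over $(0,T)$. The integrands are uniformly bounded, so Fatou's lemma gives
\[
\Delta(T)+\int_0^T\pi(\Sigma_t)\,dt\leq C\int_0^T\Delta(t)\,dt\quad\mbox{for all }T>0 .
\]
Since $\pi\geq0$, Gronwall's inequality yields $\Delta=0$, and then $\pi=0$. This proves (ii), (iii) and the convergence in (v). The two nonpositive quantities in (\ref{onesided}) now have zero sum $\mu$-a.e., so both vanish. This proves (i).

\emph{Step 4: the initial velocity.} Put $\rho(\xi)=\mu_\xi(\{-\xi\})$, so that $\mu(\{t=0\})=2\int\rho\,d\xi$. For a.e.\ $\xi$ with $\rho(\xi)>0$, the point $(t,x)=(0,2\xi)$ lies in $Z$ and satisfies (i). At this point $R^-=u_1+u_0'$ and $R^+=R^--\rho g$. Also $h_x+g\cdot u_0'=0$, because $x\mapsto h(x,u_0(x))$ has a maximum there. Substitution in (i) gives
\[
\tfrac12\rho\,|g|^2=g\cdot u_1 .
\]
Under the hypothesis of (iv) this is impossible. Hence $\mu(\{t=0\})=0$.

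For $\psi\in C_c^\infty(0,\ell;\R^n)$, the equation now shows that the derivative of $t\mapsto\int u_t\cdot\psi\,dx$ is a measure with no atom at $0$. So $(u,u_t)(t)$ tends weakly to $(u_0,u_1)$ in $H^1_0\times L^2$ as $t\downarrow0$ outside a null set. By (iii) the norms converge, and the convergence is strong. This proves (iv) and completes the proof. \hfill$\Box$

\begin{center}{\Large\bf Appendix}\end{center}

\emph{Proof of Proposition \ref{calc}:} (a) Test the equation with $\alpha(\xi)\beta(\eta)$, where $\alpha\in C_c^\infty(I)$ is arbitrary and $\beta$ ranges over a countable subset of $C^\infty_c(J)$ that is dense in $C^1_c(J)$. We find that, for a.e.\ $\xi$, the distributional derivative of $R(\xi,.)$ is $F\,d\eta-g\mu_\xi$. A function of bounded variation is bounded by the mean of its modulus plus its total variation. This gives the stated estimate, and shows that $R^*\in L^2(I)$. The argument for $S$ is identical.

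(b) For a.e.\ $\xi$, the product rule for functions of bounded variation gives
\[
d|R(\xi,.)|^2=(R^++R^-)\cdot(F\,d\eta-g\mu_\xi).
\]
The total variation of the right side is at most $2R^*(\xi)\big(\int_J|F|\,d\eta+\|g\|_\infty\mu_\xi(J)\big)$, which is integrable in $\xi$. We may therefore apply a test function and integrate in $\xi$. This proves the first identity, and the second follows by symmetry. Finally, $R+S=2u_t$ and
\[
\partial_te-\partial_x(u_t\cdot u_x)=\tfrac14\big(\partial_\eta|R|^2+\partial_\xi|S|^2\big),
\]
which gives (\ref{production}).

(c) Take a segment $[t_1,t_2]\times\{x_0\}\subset K$. For a.e.\ $x$ near $x_0$,
\[
u(t_2,x)-u(t_1,x)=\int_{(t_1+x)/2}^{(t_2+x)/2}R^+(\xi,\xi-x)\,d\xi+\int_{(t_1-x)/2}^{(t_2-x)/2}S^+(\eta+x,\eta)\,d\eta .
\]
Let $x\downarrow x_0$ through such values. The integrands are dominated by $R^*$ and $S^*$, and they converge a.e.\ to the values of $R^-$ and $S^+$ on the line $x=x_0$. Since $u$ is continuous,
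\[
u(t_2,x_0)-u(t_1,x_0)=\tfrac12\int_{t_1}^{t_2}(R^-+S^+)(t,x_0)\,dt .
\]
Letting $x\uparrow x_0$ gives the same formula with $R^++S^-$ as integrand. The mean of the two formulae is the assertion. \hfill$\Box$

\begin{thebibliography}{99}
\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.
\bibitem{AP} L. Amerio and G. Prouse, Study of the motion of a string vibrating against an obstacle, \emph{Rend. Mat.} (6) 8 (1975), 563--585.
\bibitem{BS} A. Bamberger and M. Schatzman, New results on the vibrating string with a continuous obstacle, \emph{SIAM J. Math. Anal.} 14 (1983), 560--595.
\bibitem{BNO} M. Bonafini, M. Novaga and G. Orlandi, A variational scheme for hyperbolic obstacle problems, \emph{Nonlinear Anal.} 188 (2019), 389--404.
\bibitem{BP} G. Buttazzo and D. Percivale, On the approximation of the elastic bounce problem on Riemannian manifolds, \emph{J. Differential Equations} 47 (1983), 227--245.
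\bibitem{FF} X. Fern\'andez-Real and A. Figalli, On the obstacle problem for the 1D wave equation, \emph{Math. Eng.} 2 (2020), 584--597.
\bibitem{L} J. Liouville, Sur l'\'equation aux diff\'erences partielles $\frac{d^2\log\lambda}{du\,dv}\pm\frac{\lambda}{2a^2}=0$, \emph{J. Math. Pures Appl.} 18 (1853), 71--72.
\bibitem{PV} M. Palladino and R. B. Vinter, Regularity of the Hamiltonian along optimal trajectories, \emph{SIAM J. Control Optim.} 53 (2015), 1892--1919.
\bibitem{S78} M. Schatzman, A class of nonlinear differential equations of second order in time, \emph{Nonlinear Anal.} 2 (1978), 355--373.
\bibitem{S80} M. Schatzman, A hyperbolic problem of second order with unilateral constraints: the vibrating string with a concave obstacle, \emph{J. Math. Anal. Appl.} 73 (1980), 138--191.
\bibitem{S80b} M. Schatzman, Un probl\`eme hyperbolique du 2\`eme ordre avec contrainte unilat\'erale: la corde vibrante avec obstacle ponctuel, \emph{J. Differential Equations} 36 (1980), 295--334.
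\end{thebibliography}
\end{document}
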